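# Non-combability of $\mathrm{SL}_n(\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the group $\mathrm{SL}_n(\mathbb Z)$, $n\ge4$, has no synchronous combing, whatever the lengths of the combing lines. For these $n$ this removes the quasi-geodesic hypothesis from a theorem of Epstein and Thurston.

The result follows from a unique continuation property: a $K$-Lipschitz self-map of $\mathrm{SL}_n(\mathbb Z)$ that fixes a ball of sufficiently large radius, depending only on $n$ and $K$, takes infinitely many values.

**Contents**

1. Introduction
2. Lipschitz maps of $\mathrm{SL}_n(\mathbb Z)$
3. Rigidity along the translation subgroup
4. Relation between two parabolic subgroups
5. Passage to a larger scale
6. Application to combings

## 1. Introduction

A combing of a finitely generated group is a discrete homotopy from a constant map to the identity. It joins the unit to every element by a path, in such a way that paths with adjacent endpoints remain uniformly close. Combings came from the theory of automatic groups [4], where the paths are also required to be quasi-geodesics. Epstein and Thurston proved in [4, Ch. 10] that $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$, has no combing of that kind. The definition in common use today does not restrict the lengths of the paths (see [2], [3], [9]). In this paper we show that $\mathrm{SL}_n(\mathbb Z)$, $n\geq4$, is not combable in this wider sense either.

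The proof in [4] uses cycles of exponential filling volume. That method was extended to other lattices by Hattori [6] and Wortman [12], and Leuzinger and Young [7] obtained such cycles in all non-uniform irreducible lattices of higher rank. However, coning off a cycle along a combing gives a filling whose volume depends on the lengths of the paths. Hence these results show only that the paths must be long. Long paths do give new examples: by slowing paths down, Bridson [2] found combable groups that are neither automatic nor bicombable. For the same reason Riley [10, Question 4.2.2] asks about the Heisenberg group, although it has no combing of linear length. To our knowledge, the unrestricted question for $\mathrm{SL}_n(\mathbb Z)$ was open for all $n\ge3$.

Our obstruction concerns a single stage of the homotopy, which is a Lipschitz map with finite image fixing a large ball. From such a map we construct a map $\mathbb R^{n-1}\to\mathbb R^{n-1}$ and show that the region where it has degree one can always be enlarged. The spheres in solvable subgroups that we use are of the kind introduced in [4] and used in [12]. One step, where a translation is shown to be rational, is modelled on the appearance of the commensurator in the quasi-isometric rigidity theorems of Schwartz [11] and Eskin [5]. Those theorems do not apply here, since our maps may collapse arbitrarily large sets.

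The paper is arranged as follows. Section 2 contains the definitions and the volume estimates. It also introduces random translates of a map, which are a convenient way to speak about most points of a large cube.

In Section 3 we prove that a map of degree one is close to a single translation on large sets (Proposition 3.2).

In Section 4 we show that the degrees attached to two maximal parabolic subgroups coincide (Proposition 4.3), and deduce that the translation is rational modulo the center of a Heisenberg subgroup (Proposition 4.4).

In Section 5 we move along the two parabolic subgroups in turn. The commutator of these moves increases the scale from $R$ to $R^{1.4}$ (Theorem 5.3).

In Section 6 we obtain the unique continuation property (Theorem 6.1) and the non-combability (Theorem 6.2).

## 2. Lipschitz maps of $\mathrm{SL}_n(\mathbb Z)$

This section fixes the notation and collects the estimates that are used throughout.

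### 2.1 The notion of a combing

**Definition 2.1.** A *combing* of a group $\Gamma$ with a word metric is a sequence of maps $F_t:\Gamma\to\Gamma$, $t=0,1,\dots$, with the following properties:

1. $F_0\equiv1$, and $\operatorname{dist}(F_t(x),F_{t+1}(x))\le1$ for all $x,t$;
2. for every $x$ we have $F_t(x)=x$ for all large $t$;
3. all the maps $F_t$ are $K$-Lipschitz with the same $K$.

From now on $n\ge4$, $d=n-1$, $m=n-2$, $G=\mathrm{SL}_n(\mathbb R)$, and $\Gamma=\mathrm{SL}_n(\mathbb Z)$ has the left-invariant word metric given by the elementary matrices $E_{ij}(\pm1)$. We fix $K$. The letter $C$ denotes constants depending only on $n$ and $K$. We write $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the Euclidean operator norm, and $Q_R=[-R,R]^d$.

We use the theorem of Lubotzky, Mozes and Raghunathan [8]: *for $k\geq3$, the word length of $g\in\mathrm{SL}_k(\mathbb Z)$ is at most $C_k\log(2\|g\|)$.*

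### 2.2 Subgroups and centers

For a column $v\in\mathbb R^d$, a row $a\in\mathbb R^m$, a column $b\in\mathbb R^m$ and $z\in\mathbb R$ set
$$T(v)=\begin{pmatrix}I_d&v\\0&1\end{pmatrix},\qquad h(a,b,z)=\begin{pmatrix}1&a&z\\0&I_m&b\\0&0&1\end{pmatrix}.$$
We place $\mathrm{SL}_d$ in the upper left corner and $\mathrm{SL}_m$ in the middle block. Let $P=T(\mathbb R^d)\,\mathrm{SL}_d(\mathbb R)$, and let $H$ be the Heisenberg group of all $h(a,b,z)$. Put $A(a)=h(a,0,0)$ and $B(b)=h(0,b,0)$. Writing $v=(z,b)$, we have
$$h(a,b,z)=T(v)A(a),\qquad A(a)B(b)=T\big((ab,b)\big)A(a).\tag{2.1}$$
Denote by $S\subset\mathrm{SL}_d(\mathbb Z)$ the group of all $A(a)t$ with $a\in\mathbb Z^m$ and $t\in\mathrm{SL}_m(\mathbb Z)$.

The *duality* $\iota$ is the automorphism of $G$ that takes the inverse transpose and reverses the order of the coordinates. It preserves $\Gamma$, the word metric, $H$ and $\mathrm{SL}_m$, and it interchanges the subgroups $A(\mathbb R^m)$ and $B(\mathbb R^m)$.

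Every $y\in G$ can be written in the forms
$$y=\lambda_n\begin{pmatrix}Y&c(y)\\0&1\end{pmatrix}k=\eta(y)\operatorname{diag}(\lambda_1,Y',\lambda_n)\,k',$$
where $k,k'\in \mathrm{SO}(n)$, $\eta(y)\in H$ and $\lambda_1,\lambda_n>0$. We call $c(y)\in\mathbb R^d$ the *center* of $y$ and associate with $y$ the ellipsoid $\mathcal E(y)=c(y)+Y(\text{unit ball})$. Ellipsoids are always dilated about their centers.

The maps $c$ and $\eta$ are smooth on $G/\mathrm{SO}(n)$ and are equivariant under $P$ and $H$, respectively. The $v$-coordinate of $\eta(y)$ is $c(y)$. Note that $\lambda_n$ is the length of the last row of $y$, and $1/\lambda_1$ is the length of $y^{-1}e_1$. Since non-zero integer vectors have length at least $1$, we obtain
$$\det Y=\lambda_n^{-n}\le1\ \text{ for } y\in P\Gamma,\qquad \lambda_1\le1\le\lambda_n\ \text{ for }y\in H\Gamma.\tag{2.2}$$

**Lemma 2.2.** *Let $y\in P\Gamma$ and $L\ge2$.*

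*(i) If $\|y^{-1}y'\|\le L$, then $c(y')\in L^C\mathcal E(y)$.*

*(ii) If $L\mathcal E(y)$ contains $p,p+e_1,\dots,p+e_d$, then $\|T(p)^{-1}y\|\le L^C$.*

**Proof.** (i) We have $c(yx)=c(y)+Yc(kx)$, and $|c(kx)|\le\|x\|\|x^{-1}\|$.

(ii) The hypothesis gives $\|Y^{-1}\|\le CL$. Together with $\det Y\le1$, this bounds $\|Y\|$, $\lambda_n$ and $|c(y)-p|$ by $L^C$. ∎

### 2.3 Cells

**Definition 2.3.** A map $F:\Gamma\to G$ is *admissible* if, for some $p\in P$, the map $p^{-1}F$ is a $K$-Lipschitz self-map of $\Gamma$. It is *$H$-admissible* if one can take $p\in H$.

For $x\in P\cap\Gamma$, the *translate* $F_x(y)=x^{-1}F(xy)$ is admissible, and $F_{xx'}=(F_x)_{x'}$. For $u\in\mathbb Z^d$ we abbreviate $F_{T(u)}$ to $F_u$. If $F$ is $H$-admissible, then so is its *dual* $F^\iota=\iota\circ F\circ\iota$. By [8],
$$\|F(x)^{-1}F(y)\|\le(2\|x^{-1}y\|)^C.\tag{2.3}$$

Fix a large $\iota$-invariant compact set $\Omega\subset G$, depending only on $n$. The sets $\gamma\Omega$, $\gamma\in\Gamma$, are called *cells*. All subsets of $G$ to which we extend $F$ below lie within a fixed distance of $\Gamma$, and we take $\Omega$ large enough to cover them.

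Let $\chi\geq0$ be a smooth, compactly supported, $\iota$-invariant function that is positive on $\Omega$. For $y\in\Gamma\Omega$, let $\bar F(y)\in G/\mathrm{SO}(n)$ be the Riemannian barycenter of the points $F(\gamma)\mathrm{SO}(n)$ with weights $\chi(\gamma^{-1}y)$. This smooth extension commutes with translates and with duality. Set
$$\bar c=c\circ\bar F,\qquad\bar\eta=\eta\circ\bar F,\qquad f(v)=\bar c(T(v)).$$

**Lemma 2.4.** *If $F$ is admissible, then $\bar c(\gamma\Omega)$ lies in the ellipsoid $C\mathcal E(F(\gamma))$, whose volume is at most $C$, and the Jacobian of $f$ is bounded by $C$. If $F$ is $H$-admissible, then the Haar measure of $\bar\eta(\gamma\Omega)$ is at most $C$.*

**Proof.** On $\gamma\Omega$, the map $F(\gamma)^{-1}\bar F$ has bounded image and bounded derivative. Left multiplication by $F(\gamma)$ multiplies volumes by $\det Y$ in the case of $c$, and by $(\lambda_1/\lambda_n)^{n-1}$ in the case of $\eta$. It remains to use (2.2). ∎

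Consequently, a homotopy of a cycle whose track is covered by $N$ cells changes the winding number of its image only on a set of volume at most $CN$.

### 2.4 Short spheres

Let $k\ge2$. Identify $\mathbb Z^k$ with the ring of integers of a totally real field of degree $k$, and use the real embeddings $y_1,\dots,y_k$ as coordinates on $\mathbb R^k$. The group $\mathrm{Sol}_k$ consists of the pairs $(y,t)\in\mathbb R^k\times\mathbb R^k$ with $\sum t_i=0$, where $t$ acts by $\operatorname{diag}(e^{t_i})$. By Dirichlet's unit theorem, it meets $\mathbb Z^k\rtimes\mathrm{SL}_k(\mathbb Z)$ in a cocompact lattice. We regard $\mathrm{Sol}_d$ as a subgroup of $P$, and $\mathrm{Sol}_m$ as a subgroup of $A(\mathbb R^m)\,\mathrm{SL}_m(\mathbb R)$.

**Lemma 2.5.** *Let $D\subset\mathbb R^k$ be a box in the coordinates $y_i$ with sides $s_i\in[1,s]$. There is a continuous function $t$ on $\partial D$ with $\sum t_i=0$ and $|t|\le C\log2s$, such that:*

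*(i) $t_i\le0$ on the two facets $y_i=\mathrm{const}$;*

*(ii) the sphere $\{(y,t(y))\}$ lies within a bounded distance of a set of $(C\log2s)^k$ lattice points;*

*(iii) the track $\{(y,\kappa t(y)):0\le\kappa\le1\}$ lies within a bounded distance of a set of $(C\log 2s)^k\operatorname{area}(\partial D)$ lattice points.*

**Proof.** Let $\delta_i$ be the distance from $y_i$ to the nearer end of the $i$-th side. On $\partial D$ some $\delta_i$ vanishes, so there is a unique $\varepsilon\in[(2s)^{1-k},1]$ with $\prod(\delta_i+\varepsilon)=1$. Set $t_i=\log(\delta_i+\varepsilon)$. Then (i) is clear.

Since $\delta_i\le e^{t_i}$, the point $(y,t(y))$ is within a bounded distance of $(y',t(y))$, where $y'$ is a corner of $D$. This gives (ii).

At a height $t'$ reached by the track of the $i$-th facet, we have $t_i'\le0$ and $e^{t_j'}\le2s_j$. Hence the number of unit balls needed to cover this facet at that height is at most
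$$C\prod_{j\ne i}s_je^{-t_j'}=Ce^{t_i'}\prod_{j\neq i}s_j\le C\operatorname{area}(\partial D).$$
Summing over a net of heights gives (iii). ∎

### 2.5 Random maps

All objects below depend on a parameter $M$ tending to infinity along a sequence. A *scale* is a number $M^\alpha$ with fixed $\alpha>0$. Set
$$\Lambda=\exp\big((\log M)^{1/2}\big),\qquad\sigma=\exp\big((\log M)^{2/3}\big).$$
In the list $\log M,\Lambda,\sigma,M$, each term grows faster than every power of the preceding one.

A quantity is *mild* if its norm is at most $\Lambda^{O(1)}$, and *negligible* if it is $O(\Lambda^{-\epsilon})$ for a fixed $\epsilon>0$. We write $y\approx y'$ if $y^{-1}y'$ is mild. An event holds *with high probability* (whp) if its complement has negligible probability.

The implied constants in a conclusion depend only on $n$, $K$ and the constants in the hypotheses. In particular, statements of the form "for each $g$, whp" are uniform in $g$, and we may intersect $(\log M)^{O(1)}$ such events. By Markov's inequality, an event that holds whp still holds whp after conditioning on a random parameter, outside a negligible set of values of that parameter.

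A *random map* is a random admissible map taking finitely many values. Auxiliary uniform random points are always chosen independently of it.

**Definition 2.6.** A random map $F$ is called

- *$R$-stationary* if, for each $u\in\mathbb Z^d\cap Q_R$, the laws of $F_u$ and $F$ are at negligible total variation distance;
- *aligned* if $F(1)\approx1$ whp;
- *regular* if it is aligned and $\deg(f,Q_\sigma,w)=1$ whp, where $w$ is uniform in $[0,1]^d$.

**Example 2.7.** The identity map is regular. For any $F$, any scale $R$ and $u$ uniform in $\mathbb Z^d\cap Q_R$, the random map $F_u$ is $R^\alpha$-stationary for every fixed $\alpha<1$.

**Lemma 2.8.** *(i) Let $F$ be aligned and $R$-stationary. Let $D'\subset D\subset Q_{R/2}$ be parallelepipeds such that $D'$ contains a cube of side $\sigma$, $D'+Q_{2\sigma}\subset D$ and $\operatorname{vol}D\le C\operatorname{vol}D'$. Let $p$ be uniform in $D'$. Then whp all preimages of $p$ in $D$ under $f$ are at mild distance from $p$. Moreover, $F$ is regular if and only if $\deg(f,D,p)=1$ whp.*

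*(ii) Let $(F,\tau)$ be a random pair, where $\tau\in\mathbb R^d$ is mild whp. Let $u$ be uniform in $\mathbb Z^d\cap Q_R$ for a scale $R$. Then $F_u$ is regular if and only if $(T(-\tau)F)_u$ is regular.*

**Proof.** (i) By stationarity, the expected number of lattice points $u$ near $D$ with $F(T(u))\not\approx T(u)$ is a negligible multiple of $\operatorname{vol}D$. By Lemma 2.4, whp $p$ is not in the image of their cells. On the other cells $f$ has mild displacement. Hence whp the degree over $D$ equals the degree over $\lfloor p\rfloor+Q_\sigma$, and stationarity gives the last claim.

(ii) Both maps are $R^{1/2}$-stationary, and one is aligned if the other is. Apply (i), noting that the conditional laws of $p$ and $p+\tau$ differ negligibly. ∎

## 3. Rigidity along the translation subgroup

In this section we show that the displacement of a map of degree one is essentially constant on large cubes. The reason is that the winding number of the image of a box, after a small correction, jumps only across a few ellipsoids.

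### 3.1 Anchored points

Fix a small $\theta_0>0$ depending only on $n$, and put $\Delta=R^{\theta_0}$. In this subsection the exponents in the expressions $\Delta^C$ depend only on $n$, and $\theta_0$ is chosen so that all these expressions are less than $R^{0.0001}$.

**Definition 3.1.** A point $w\in Q_R$ is *anchored* for $(F,R)$ if it is a regular value of $f$, all its preimages in $Q_{2R}$ lie within distance $\Delta$ of $w$, and $\deg(f,Q_{2R},w)=1$.

**Proposition 3.2.** *Let $F$ be a random map, let $R$ be a scale, and let $w$ be uniform in $Q_R$. For anchored $w$ one can choose $\tau=\tau(F,w)\in\mathbb Z^d\cap Q_\Delta$ with the following property. Fix $u\in Q_{R^{0.99}}$, and let $x$ be a uniform lattice point and $p$ a uniform point of $w+u+Q_{\Delta^3}$. Then, whp, either $w$ is not anchored or*
$$F(T(x))\approx T(x+\tau)\quad\text{and}\quad\deg(f,p+Q_{\Delta^2},p)=1.\tag{3.1}$$

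Note that $F$ is not assumed to be aligned, and that the exceptional probability is negligible however many points fail to be anchored. This is what prevents errors from accumulating in Section 6.

**Proof.** We may assume that $F$ is deterministic. For a regular value $q$ put
$$X(q)=\{v-q:\ v\in Q_{2R},\ f(v)=q\}.$$
Each point of $X(q)$ carries the sign of the Jacobian. For a covector $\lambda$, let $N_\lambda(q;s,t)$ be the sum of the signs of those $\xi\in X(q)$ with $s<\lambda(\xi)<t$. By Lemma 2.4, $\int\#X(q)\,dq\le CR^d$. Hence $\#X(q)\le\Lambda$ whp when $q$ is uniform in a translate of $Q_R$.

In Steps 1–3 we fix $u_0$ with $|u_0|\le2R^{0.99}$ and compare $X(w)$ with $X(w')$, where $w'=w+u_0$.

*Step 1. Two nearly parallel covectors.* Let $U\in\mathrm{SL}_d(\mathbb Z)$ be the unipotent Jordan block fixing $e_1$, and let $j$ be uniform among the integers in $[1,\Lambda^3]$. Let $\ell$ be $y_1\circ U^{-j}$ divided by its norm.

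Since $y_1(e_1)\neq0$, the map sending $\xi\in\mathbb R^d$ to the polynomial $j\mapsto y_1(U^{-j}\xi)$ is injective. This polynomial has degree less than $d$. By Lagrange interpolation, for each $\xi$ and for all but at most $d-1$ values of $j$,
$$|\ell(\xi)|\ge\Lambda^{-6d}|\xi|.\tag{3.2}$$
Thus whp (3.2) holds for all differences of points of $\{0\}\cup X(w)\cup X(w')$.

By the unit theorem, there is $E\in\mathrm{SL}_d(\mathbb Z)$ with $y_i\circ E=\alpha_iy_i$, where $0<\alpha_1<1$ and $\alpha_i>1$ for $i\ge2$. Choose a fixed power $V$ of $U$ such that $y_1\circ V^{-1}$ is proportional to $y_1+\sum_{i\ge2}\kappa_iy_i$ with some $\kappa_i\neq0$. The covector $y_1\circ(U^jE^kV)^{-1}$ is then proportional to
$$\Big(y_1+\sum_{i\ge2}\kappa_i(\alpha_1/\alpha_i)^ky_i\Big)\circ U^{-j}.$$
Divide the last expression by the norm of $y_1\circ U^{-j}$ and call the result $\ell'$. For a suitable $k\asymp\log\Delta$ we have $|\ell(\xi)-\ell'(\xi)|\le\Delta^{-2}|\xi|$, while the angle between $\ell$ and $\ell'$ is at least $\Delta^{-C}$.

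Each $\lambda\in\{\ell,\ell'\}$ has the following property. There is a path $1=g_0,\dots,g_l=g$ in $\mathrm{SL}_d(\mathbb Z)$, of mild length and with steps in $\{U,E,V\}$, such that
$$\lambda\ \text{is proportional to}\ y_1\circ g^{-1},\qquad\|g_i^{\pm1}\|\le\Delta^C,\qquad\lambda\circ g_i\ \text{is mild}.\tag{3.3}$$
Indeed, one takes the prefixes of the word $U^j$ or $U^jE^kV$, respectively.

Write $u_0=u_1+u_2$ with $\ell(u_1)=\ell'(u_2)=0$ and $|u_1|,|u_2|\le R^{0.995}$. Put $w''=w+u_1$. Conditionally on $j$, this point lies in $Q_{2R}$ and has density at most $CR^{-d}$. Hence whp (3.2) holds on $X(w'')$ as well. It follows that whp, for all $\xi\in X(w)\cup X(w')\cup X(w'')$,
$$\min(|\ell(\xi)|,|\ell'(\xi)|)\le4\Delta\ \Longrightarrow\ |\xi|<\Delta^2.\tag{3.4}$$
Let $\mathcal G$ be the event that all these instances of (3.2) hold and that each of the three sets has at most $\Lambda$ points.

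*Step 2. Sliding along a hyperplane.* Let $s\in[-4\Delta,-3\Delta]$ and $t-s\in[\Delta,7\Delta]$ be independent and uniform. We claim that
$$\mathbb P\big(\mathcal G,\ N_\ell(w;s,t)\ne N_\ell(w'';s,t)\big)\le\Lambda^{O(1)}/\Delta.\tag{3.5}$$
Put $\lambda=\ell$ and $r=R^{0.999}$, fix the value of $t-s$, and consider
$$D=\{0<\lambda<t-s,\ \ |y_i\circ g^{-1}|<r\ \text{ for }i\ge2\},$$
$$W=\{3\Delta\le\lambda\le4\Delta,\ \ |y_i\circ g^{-1}|\le r/2\ \text{ for }i\ge2\}.$$
Let $\mathcal A$ be the area of the facet $\lambda=0$ of $D$. Then $\operatorname{vol}W\asymp\Delta\mathcal A$ and $r^{d-1}\le\Lambda^{O(1)}\mathcal A$.

Fix $o\in\mathbb R^d$. Move the cycle $T(o+\partial D)$ by right multiplication along the path (3.3). At $g_i$ it is covered by at most
$$C\operatorname{vol}(\partial D+g_iQ_1)\le C\mathcal A\,|\lambda\circ g_i|+\Delta^Cr^{d-2}\le\Lambda^{O(1)}\mathcal A$$
cells. At $g$ it is the boundary of a box in $g\,\mathrm{Sol}_d$, and we move it further to the sphere of Lemma 2.5. The whole track is covered by $\Lambda^{O(1)}\mathcal A$ cells. Therefore, outside a set of volume $\Lambda^{O(1)}\mathcal A$, the function $\deg(f,o+D,\cdot)$ equals the winding number of the image of this sphere.

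That image lies in $(\log M)^{O(1)}$ ellipsoids of volume at most $C$. The winding numbers about $q$ and $q+u_1$ agree unless the segment $[q,q+u_1]$ meets one of these ellipsoids, say $\mathcal E$. The points $q\in o+W$ for which this happens lie in $(\mathcal E\cap W')+[-u_1,0]$, where $W'=o+W+[0,u_1]$. The set $\mathcal E\cap W'$ is convex. Since $\lambda(u_1)=0$, its projection along $u_1$ has area at most $\Delta^Cr^{d-2}$. So these points occupy a volume of at most $C+|u_1|\Delta^Cr^{d-2}\le\mathcal A$.

We conclude that, for every $o$, the proportion of $\zeta\in W$ with
$$\deg(f,o+D,o+\zeta)\ne\deg(f,o+D,o+\zeta+u_1)$$
is at most $\Lambda^{O(1)}/\Delta$. Now take $\zeta$ uniform in $W$, and set $s=-\lambda(\zeta)$ and $o=w-\zeta$. On $\mathcal G$, by (3.4), the two degrees are $N_\ell(w;s,t)$ and $N_\ell(w'';s,t)$. Integration over $o\in Q_{2R}$ gives (3.5).

The argument used only (3.3) and (3.4), so it also compares $N_{\ell'}(w'';s,t)$ with $N_{\ell'}(w';s,t)$. Further, on $\mathcal G$, the numbers $N_\ell$ and $N_{\ell'}$ at $w'$ or at $w''$ can differ only if $s$ or $t$ is within distance $1$ of some $\ell(\xi)$. This has probability at most $C\Lambda/\Delta$. Hence (3.5) holds with $w'$ in place of $w''$.

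By Markov's inequality, there is a mild number $L\geq1$ such that whp, for some $s\in[-4\Delta,-3\Delta]$,
$$N_\ell(w;s,t)=N_\ell(w';s,t)\quad\text{for all }t\in[-2\Delta,3\Delta]\text{ outside a set of length }L.\tag{3.6}$$

*Step 3. The choice of $\tau$.* Let $w$ be anchored. Join two points of $X(w)$ if their distance is at most $10L\Lambda^{6d}$. The signs add up to $1$, so some connected component $Z$ has a non-zero sum of signs. Let $-\tau$ be a point of $Z$, rounded towards $0$. This choice does not depend on $j$ or $u_0$, and on $\mathcal G$ the diameter of $Z$ is mild.

Assume $\mathcal G$ and (3.6). Cut $\ell(X(w))$ into groups at the gaps longer than $10L$. By (3.2), $\ell(Z)$ is a union of groups, so one of its groups has a non-zero sum of signs. Choose two values of $t$ that satisfy (3.6), one on each side of this group and within $2L$ of it. Then $N_\ell(w';s,t)$ takes different values at these two points. Hence there are $\xi'\in X(w')$ and $\xi\in Z$ with $|\ell(\xi'-\xi)|\le10L$. By (3.2), the vector $\xi'+\tau$ is mild.

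We have proved that whp, if $w$ is anchored, then $w+u_0$ has a preimage at mild distance from $w+u_0-\tau$.

*Step 4. Proof of (3.1).* Up to a negligible change of law, $x=\lfloor w+u+u'-\tau\rfloor$ with $u'$ uniform in $Q_{\Delta^3}$. Apply Step 3 to $u_0=u+u'$ and to $u_0=u+u'+e_i$ for $i=1,\dots,d$. By (2.3) and Lemma 2.2(i), a mild dilate of $\mathcal E(F(T(x)))$ contains all $d+1$ points $w+u_0$. Lemma 2.2(ii) gives the first relation in (3.1).

The same argument applies to the adjacent cubes of the same size. By Lemma 2.4, whp $p$ is not in the image of any cell of these cubes for which the first relation fails. Then all preimages of $p$ in $p+Q_{\Delta^2}$ are at mild distance from $p-\tau$. Together with (3.4), this shows that
$$\deg(f,p+Q_{\Delta^2},p)=N_\ell(p;s,t)\quad\text{for } t\in[2\Delta,3\Delta].$$
By (3.6) with $w'=p$, this number equals $N_\ell(w;s,t)=1$. ∎

### 3.2 Change of basis

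From now on $\theta>0$ is a small constant depending only on $n$ and $K$, which will be decreased finitely many times. For $g\in\mathrm{SL}_d(\mathbb Z)$ put $c_g=c(F(g))$. Since $gT(u)=T(gu)g$, the translate $F_g$ of an $R$-stationary map is $R/(C\|g\|)$-stationary.

**Proposition 3.3.** *Let $F$ be regular and $R$-stationary for a scale $R$, and put $R_1=R^{0.999}$. For each $g\in\mathrm{SL}_d(\mathbb Z)$ with $\|g\|\le R^\theta$, the following holds.*

*(i) A uniform point $w\in Q_{R_1}$ is whp anchored for $(F_g,R_1)$.*

*(ii) For each $u\in\mathbb Z^d\cap Q_{R^{0.98}}$, whp $F(T(u)g)\approx T(u+c_g)\,g$.*

*(iii) If $F_g$ is aligned, then it is regular.*

**Proof.** (i) By (2.3), $\|F_g(1)\|\le R^{C\theta}$ whp. As in Lemma 2.8, it follows that whp all preimages of $w$ in $Q_{2R_1}$ lie within distance $R^{C\theta}\le R_1^{\theta_0}$ of $w$.

The degree in question is that of the map $v\mapsto\bar c(T(v)g)$ over $gQ_{2R_1}$ at the point $gw$. By [8], $g$ is joined to $1$ in $\mathrm{SL}_d(\mathbb Z)$ by a path of length $O(\log R)$ whose elements have norm at most $R^{C\theta}$. Moving the boundary along this path gives a track covered by $R_1^{d-1}R^{C\theta}$ cells. So whp the degree equals $\deg(f,gQ_{2R_1},gw)$, which is $1$ by Lemma 2.8(i).

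(ii) Apply Proposition 3.2 to $F_g$ at scale $R_1$, with the vectors $0$ and $u'=g^{-1}u$. For $F'=(F_g)_x$ we obtain, whp, $F'(1)\approx T(\tau)$ and $F'(T(u'))\approx T(u'+\tau)$. Hence
$$F'(T(u'))\approx T\big(u'+c(F'(1))\big).$$
By stationarity, this relation holds whp for $F_g$ in place of $F'$. Multiplying it by $g$ on the left, we obtain (ii).

(iii) This follows from (i) and Lemma 2.8(i). ∎

## 4. Relation between two parabolic subgroups

Here we compare the behavior of a map on $P$ and on $\iota(P)$. Both groups contain $H$ and $S$.

### 4.1 A common translation

By Proposition 3.3(ii) and the Lipschitz property, for each $g$ and each generator $s$ of $\mathrm{SL}_d(\mathbb Z)$,
$$g^{-1}(c_g-c_{gs})\ \text{ is mild whp}.\tag{4.1}$$

**Lemma 4.1.** *Let $r$ be a scale. Let random vectors $c_g\in\mathbb R^d$ satisfy (4.1) for $\|g\|\le r^C$, where $C$ is large enough. Then there is a vector $\tau$, depending only on these vectors, such that for each $g\in S$ with $\|g\|\le r$ the vector $g^{-1}(c_g-\tau)$ is mild whp.*

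**Proof.** With $v=(z,b)$ associate the affine function $\varphi_v(a)=z-ab$ of a row $a$. For $a\in\mathbb R^m$ and $t\in\mathrm{SL}_m(\mathbb Z)$, the *tile* of $g=A(a)t$ is the set $a+[-1,1]^mt^{-1}$. Since $g^{-1}v=(z-ab,\,t^{-1}b)$, the norm $|g^{-1}v|$ is comparable to the maximum of $|\varphi_v|$ on the tile.

For non-integer $a$, define $c_g$ by replacing $a$ with $\lfloor at\rfloor t^{-1}$. Set $\varphi(a,t)=\varphi_{c_g}(a)$ and $\varphi(a)=\varphi(a,1)$. Write $\doteq$ for equality whp up to a mild error. By (4.1),
$$\varphi(a',t)\doteq\varphi_{c_g}(a')\quad\text{for each }a'\text{ in the tile of }g,\tag{4.2}$$
and $\varphi(a,ts)\doteq\varphi(a,t)$ for the generators $s$ of $\mathrm{SL}_m(\mathbb Z)$. Hence
$$\varphi(a,t)\doteq\varphi(a)\tag{4.3}$$
whenever $t$ has word length at most $C\log r$ in $\mathrm{SL}_m(\mathbb Z)$.

Choose $t_0\in\mathrm{SL}_m(\mathbb Z)$ and a row $e\neq0$ with $et_0^{-1}=\mu e$, where $\mu>1$. By Zariski density, there is a finite set $\mathcal D$ of rows $el^{-1}$, $l\in\mathrm{SL}_m(\mathbb Z)$, on which no non-zero quadratic form vanishes. The tile of $A(a)lt_0^k$ contains a segment of length $\asymp\mu^k$ in the direction $el^{-1}$. By (4.2) and (4.3), the function $\varphi$ is therefore affine, in the sense of $\doteq$, on each triple of points of norm at most $r^C$ lying on a line with direction in $\mathcal D$.

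Let $\Pi$ be a parallelepiped with equal sides and with edge directions in $\mathcal D$ that contains the tiles of all $g\in S$ with $\|g\|\le r$. Let $\psi$ be the multi-affine polynomial that agrees with $\varphi$ at the vertices of $\Pi$. Successive interpolation gives $\varphi\doteq\psi$ at each point of $\Pi$. Thus the second differences of $\psi$ in the directions $\mathcal D$ are mild whp.

A polynomial for which all these second differences vanish has zero Hessian. Rescale $\Pi$ to unit size. Then $\psi$ lies in a fixed finite-dimensional space, where finitely many of these differences control the distance to the affine functions. Hence there is $\tau$ with $\varphi\doteq\varphi_\tau$ at each point of $\Pi$.

Applying (4.2) at the vertices of the tile, we obtain the claim for all $g=A(a)t$ for which $t$ satisfies (4.3). For $m\ge3$ this finishes the proof, by [8].

For $m=2$ it remains to prove (4.3) for an arbitrary $t$. We have already proved the claim for $g=1$ and $g=E_{1j}(k)$. It shows that all coordinates of $c_1-c_{E_{1j}(k)}$, except the first, are mild whp. Apply this to the family $\pi^{-1}g_0^{-1}c_{g_0\pi g\pi^{-1}}$, where $\pi$ is a permutation matrix; this family also satisfies (4.1). We find that all coordinates of
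$$g_0^{-1}\big(c_{g_0}-c_{g_0E_{ij}(k)}\big),$$
except the $i$-th, are mild whp. For $i,j\ge2$, the first coordinate gives $\varphi(a,tE_{ij}(k))\doteq\varphi(a,t)$. By the Euclidean algorithm, $t$ is a product of $O(\log r)$ such matrices, with partial products of norm at most $r^C$. This proves (4.3). ∎

### 4.2 Duality preserves the degree

Let $D_0\subset\mathbb R^m$ be the box in the coordinates $y_i$ that is centered at $0$ and has all sides $\sigma$. Let $\Sigma_0\subset S$ be the set of lattice points given for $D_0$ by Lemma 2.5(ii), and put $\Sigma=\Sigma_0\cup\iota(\Sigma_0)\cup\{1\}$. This set consists of $(\log M)^{O(1)}$ elements of norm $\sigma^{O(1)}$.

**Definition 4.2.** A random $H$-admissible map is *pinned* if whp $F(g)\approx g$ for all $g\in\Sigma$.

Clearly, the dual of a pinned map is pinned.

**Proposition 4.3.** *Let $F$ be pinned, and let both $F$ and $F^\iota$ be $R$-stationary for some scale $R$. Then $F$ is regular if and only if $F^\iota$ is regular.*

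**Proof.** Let $\mathcal U=\{h\in H:\|h^{\pm1}\|<\sqrt\sigma\}$, and consider the condition
$$\deg(\bar\eta|_H,\ p\,\mathcal U,\ p)=1\ \text{ whp},\tag{4.4}$$
where $p$ is uniform in a bounded fundamental domain for the left action of $H\cap\Gamma$. By the two stationarity assumptions, the law of $F$ changes negligibly under translation by elements of $H\cap\Gamma$ of norm $\sigma^{O(1)}$. So (4.4) does not depend on the fundamental domain, and it holds for $F$ if and only if it holds for $F^\iota$. It suffices to show that (4.4) is equivalent to the regularity of $F$.

Use the coordinates $(v,a)$ on $H$ from (2.1), so that $\bar\eta=(\bar c,\bar a)$. Let $r=\sigma^C$ with $C$ large, and let $p=(w,a_0)$ be uniform in $Q_{r/2}\times\frac12D_0$. The proof of Lemma 2.8(i), with the second part of Lemma 2.4, shows that (4.4) holds if and only if $\deg(\bar\eta,Q_r\times D_0,p)=1$ whp. In view of Lemma 2.8(i), it remains to prove that whp
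$$\deg(\bar\eta,Q_r\times D_0,p)=\deg(f,Q_r,w).\tag{4.5}$$

Attach a collar to $D_0$, and map the resulting disc $\tilde D$ to $\mathrm{Sol}_m$ by sending the collar to the track of Lemma 2.5. The $a$-coordinate gives a map $a:\tilde D\to D_0$ that collapses the collar onto $\partial D_0$. Extend $(\bar c,\bar a)$ to $Q_r\times\tilde D$ by $(v,\beta)\mapsto\bar\eta(T(v)\beta)$. By Lemma 2.4, the following three statements hold whp.

1. The point $p$ is not in the image of $Q_r\times(\text{collar})$. Indeed, this set is covered by $r^d\sigma^{m-1}(\log M)^{O(1)}$ cells.
2. The point $w$ is not in $\bar c(\partial Q_r\times\tilde D)$. Indeed, this set is covered by $r^{d-1}\sigma^{O(1)}$ cells, with an exponent that does not depend on $r$.
3. The point $w$ is not in the $\bar c$-image of the cell of any $\gamma=T(u)g$ with $u\in Q_{2r}$, $g\in\Sigma_0$ and $F(\gamma)\not\approx\gamma$. Indeed, $F$ is pinned and stationary, so the expected number of such $\gamma$ is a negligible multiple of $r^d$.

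By statement 1, we may replace $D_0$ with $\tilde D$ on the left of (4.5). Consider a boundary point $(v,\beta)$ of $Q_r\times\tilde D$ at which $\bar c=w$. By statement 2, $\beta=(a,t)$ lies on the sphere, say over a facet $y_i=\pm\sigma/2$. By statement 3 and Lemma 2.5(i),
$$|y_i(\bar a-a)|\le\Lambda^{O(1)}e^{t_i}<\sigma/4.$$
So the segment from $\bar a$ to $a$ misses $a_0$. By homotopy invariance of the degree, we may replace $(\bar c,\bar a)$ with $(\bar c,a)$. The degree of the latter map at $p$ is $\deg(\bar c(\cdot,a_0),Q_r,w)$. By statement 2, it does not change when $a_0$ is moved to $0$. This proves (4.5). ∎

### 4.3 Rationality

If $F$ is $H$-admissible, then it takes values in a coset $h\Gamma$ with $h\in H$. The coordinates $a$ and $b$ of $h$ are determined by $F$ modulo $\mathbb Z^m$.

**Proposition 4.4.** *Let $F$ be $H$-admissible, regular and $R$-stationary, with values in $h\Gamma$. There is a vector $\tau=\tau(F)\in\mathbb R^d$, mild whp, such that:*

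*(i) for each $u\in\mathbb Z^d\cap Q_{R^{0.98}}$ and each $g\in S$ with $\|g\|\le R^\theta$, whp $F(T(u)g)\approx T(\tau)T(u)g$;*

*(ii) whp the $b$-coordinates of $T(-\tau)h$ are rational numbers with mild denominators.*

**Proof.** Proposition 3.3(ii) and Lemma 4.1 give a vector $\tau$ that satisfies (i). It is mild whp because $F$ is aligned. Let $u$ be uniform in $\mathbb Z^d\cap Q_{R^{0.97}}$, let $a$ be a uniform integer row with $|a|\le R^{\theta/2}$, and set
$$F'=(T(-\tau)F)_{T(u)A(a)}.$$
By (i), $F'$ is pinned. By Lemma 2.8(ii) and Proposition 3.3(iii), it is regular. Both $F'$ and its dual are $R^{\theta/3}$-stationary, even conditionally on $F$. By Proposition 4.3, the dual of $F'$ is regular. Outside a negligible set of values of $F$, it remains regular after conditioning on $F$. Fix such a value.

The map $F'$ takes values in $h'\Gamma$ with $h'\in H$. We can choose the $b$-coordinates $\beta_2,\dots,\beta_{n-1}$ of $h'$ to be the fractional parts of those of $T(-\tau)h$, so that they are now deterministic.

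Put $\rho=R^{\theta^2/4}$ and fix $i$. Let $p/q$ be the last convergent of $\beta_i$ with $q\le\rho$, and let $p'/q'$ be the preceding one (with $p'/q'=1/0$ if there is none). Then
$$|p-q\beta_i|\le1/\rho,\qquad|p'-q'\beta_i|\le1/q.$$
Let $g'\in\Gamma$ act on the coordinates $i,n$ by the matrix with columns $(p,q)$ and $\pm(p',q')$. It belongs to $\iota(\mathrm{SL}_d(\mathbb Z))$. By Proposition 3.3(ii) applied to the dual of $F'$, whp $F'(g')\approx xg'$ for some $x\in\iota(T(\mathbb R^d))$.

The $i$-th row of $h'^{-1}xg'$ has only the entries $p-q\beta_i$ and $\pm(p'-q'\beta_i)$, so its length is at most $2/q$. On the other hand, the $i$-th row of $h'^{-1}F'(g')\in\Gamma$ has length at least $1$. Hence $q$ is mild.

Thus we obtain (ii) by changing $\tau$ by at most $1/\rho$. After decreasing $\theta$, this change does not affect (i). ∎

## 5. Passage to a larger scale

In this section we iterate the preceding results a bounded number of times. Call a random $H$-admissible map, with values in $h\Gamma$, *rational* if whp the coordinates $a,b$ of $h$ are rational with a mild common denominator. This property is preserved by duality and by translation by elements of $S$ and of $H\cap\Gamma$.

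**Lemma 5.1.** *Let $F$ be $R$-stationary, regular, pinned and rational. Then $F_g$ is regular, pinned and rational for each $g\in S$ with $\|g\|\le R^{\theta/2}$.*

**Proof.** Let $\tau=(z,b)$ be given by Proposition 4.4. Whp the coordinates of $b$ are differences of rational numbers with mild denominators, so their own denominators are mild.

Since $F$ is pinned, whp $s^{-1}\tau$ is mild for all $s\in\Sigma_0$. Then the affine function $\varphi_\tau$ from Lemma 4.1 is mild on $\partial D_0$, so that $|b|\le\Lambda^{O(1)}/\sigma$. It follows that $b=0$ whp.

Now $T(\tau)$ is mild and commutes with $H$ and $S$. Proposition 4.4(i) therefore gives $F(gs)\approx gs$ for all $s\in\Sigma$, whp. So $F_g$ is pinned, and it is regular by Proposition 3.3(iii). ∎

**Lemma 5.2.** *Let $r$ be a scale and let $\varepsilon>0$. For a uniform integer row $a$ with $|a|\le r$, whp there is a chain $1=g_0,g_1,\dots,g_l=A(a)$ in $S$ of bounded length such that*
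$$\|g_i\|\le\Lambda^{O(1)}r,\qquad\|(g_i^{-1}g_{i+1})^{\pm1}\|\le M^\varepsilon.$$

**Proof.** Write $a=\lfloor\alpha\rfloor$, where $\alpha$ is uniform in a real cube. The direction of $\alpha$ has bounded density on the sphere. For $1\le\lambda\le r$, let $Z_\lambda$ be the symmetric cylinder with axis $\mathbb R\alpha$, half-length $\lambda$ and radius $\lambda^{-1/(m-1)}$. Its volume does not depend on $\lambda$. The probability that $\Lambda^{-1}Z_\lambda$ contains a non-zero integer point is at most
$$C\sum_{0<|\xi|\le2\lambda/\Lambda}\frac{1}{\lambda\,(\Lambda|\xi|)^{m-1}}\le C\Lambda^{-m}.$$
If there is no such point, then by Minkowski's second theorem there is $t_\lambda\in\mathrm{SL}_m(\mathbb Z)$ with
$$\Lambda^{-O(1)}Z_\lambda\subset[-1,1]^mt_\lambda^{-1}\subset\Lambda^{O(1)}Z_\lambda .$$
We may take $t_1=1$. Fix a large integer $k$, let $\lambda$ run through $1,r^{1/k},r^{2/k},\dots,r$, and consider the chain
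$$t_1,\ \dots,\ t_r,\ A(\alpha)t_r,\ \dots,\ A(\alpha)t_1 .$$

The row $\alpha$ and the standard basis vectors lie in $CrZ_\lambda$, so all these elements have norm at most $\Lambda^{O(1)}r$. The middle step is $A(\alpha t_r)$, which is mild. The other steps and their inverses have norm at most $\Lambda^{O(1)}r^{1/k}$. It remains to replace each element by an element of $S$ at bounded distance, taking $A(a)$ for the last one. ∎

**Theorem 5.3.** *Let $F$ be a regular $R$-stationary random map with values in $\Gamma$. Then there is a random $v\in\mathbb Z^d$, independent of $F$, such that $F_v$ is regular and $R^{1.4}$-stationary.*

**Proof.** We first gain stationarity in the direction $e_1$. Take $\tau$ from Proposition 4.4, take $u$ uniform in $\mathbb Z^d\cap Q_{R^{0.97}}$, and put $F^0=(T(-\tau)F)_u$. This map is $R^{0.96}$-stationary, pinned and rational, and it is regular by Lemma 2.8(ii).

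Let $a$ be a uniform integer row with $|a|\le R^{0.8}$, and let $b$ be a uniform integer column with $|b|\le R^{0.7}$. Set $v_0=(ab,b)$. We translate $F^0$ successively by $A(a)$, $B(b)$ and $A(a)^{-1}$.

*First move.* Fix a value of $a$ for which the chain $(g_i)$ of Lemma 5.2 exists, with $\varepsilon$ small. Every $F^0_{g_i}$ is $R^{0.1}$-stationary. Applying Lemma 5.1 a bounded number of times, we see that $F^0_{A(a)}$ is regular, pinned and rational. The same is then true of $F^1=F^0_{A(a)}$ with random $a$. Since
$$F^1_{h(a',0,z')}=\big(F^0_{(z',0)}\big)_{A(a+a')},$$
the dual of $F^1$ is $R^{0.79}$-stationary. It is regular by Proposition 4.3.

*Second move.* Apply Lemma 5.2 to $\iota(B(b))$, and Lemma 5.1 to the dual of $F^1$. Along this chain all the maps are $R^{0.05}$-stationary. Hence $F^2=F^1_{B(b)}$ is pinned and rational, and its dual is regular. By (2.1),
$$F^2=\big(F^0_{v_0}\big)_{A(a)}.$$
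Conditionally on $(a,b)$, the map $F^0_{v_0}$ is $R^{0.96}$-stationary, because the matrices $T(\cdot)$ commute. So $F^2$ is $R^{0.1}$-stationary, and it is regular by Proposition 4.3.

*Third move.* Condition on $(a,b)$, discarding a negligible set of values, and follow the chain $(g_i)$ backwards. Every $(F^0_{v_0})_{g_i}$ is $R^{0.1}$-stationary. By Lemma 5.1, $F^0_{v_0}$ is regular. By Lemma 2.8(ii), so is $F_{u+v_0}$.

Let us show that the law of $u+v_0$ changes negligibly when we add $ke_1$ with $|k|\le R^{1.4}$. Whp $|b|\ge R^{0.69}$. Given such a $b$, choose an integer row $a'$ with $|a'|\le R^{0.71}$ and $|k-a'b|\le|b|$. Adding $ke_1$ amounts to shifting $a$ by $a'$ and $u$ by $(k-a'b)e_1$. Both shifts change the laws negligibly.

Now let $\pi\in\mathrm{SL}_d(\mathbb Z)$ be a signed permutation matrix. By Proposition 3.3(iii), translation by $\pi^{\pm1}$ preserves regularity. Applying the construction to $F_\pi$ and translating back by $\pi^{-1}$, we obtain the same conclusion in the direction $\pi e_1$.

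Translation by an independent vector preserves $R$-stationarity. We may therefore treat $e_1,\dots,e_d$ in turn, with independent random vectors. Their sum is the required $v$. ∎

## 6. Application to combings

We can now prove the main results.

**Theorem 6.1.** *For every $n\ge4$ and every $K$ there is $R_0$ with the following property. If a $K$-Lipschitz map $F:\mathrm{SL}_n(\mathbb Z)\to\mathrm{SL}_n(\mathbb Z)$ fixes all the matrices $T(u)$ with $u\in\mathbb Z^{n-1}$, $|u|\le R_0$, then $F$ takes infinitely many values on $T(\mathbb Z^{n-1})$.*

**Proof.** Say that $F$ *attains* $R$ if, for some $x,\tau\in\mathbb Z^d$, at least half of the volume of $Q_R$ consists of points anchored for $((T(-\tau)F)_x,R)$.

If $F$ fixes $T(u)$ for $|u|\le3R$, then $|f(v)-v|\le C$ on $Q_{2R}$. Hence $F$ attains $R$, provided that $R$ is large. If $F$ takes finitely many values on $T(\mathbb Z^d)$, then $f$ is bounded. Anchored points lie in a translate of the image of $f$, so in this case the attained numbers are bounded above.

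Suppose that the theorem fails. Then there are $K$-Lipschitz maps $F$ and numbers $M\to\infty$ such that $F$ attains $M$ but attains no number greater than $2M$. We use this sequence of values of $M$ as the parameter of Section 2.5.

Apply Proposition 3.2, with $R=M$, to the map that witnesses that $M$ is attained; we denote this map again by $F$. Condition on $w$ being anchored, an event of probability at least $1/2$. Take $u$ uniform in $\mathbb Z^d\cap Q_{M^{0.98}}$, and with $\tau$ and $x$ as in that proposition, put
$$F'=(T(-\tau)F)_x .$$
This random map is $M^{0.97}$-stationary, and it is aligned by (3.1).

Let us check that $F'$ is regular. Let $p_0$ be uniform in $Q_{\Delta^3/2}$, and put $p=x+\tau+p_0$. The degree for $F'$ over $Q_{\Delta^3}$ at $p_0$ is $\deg(f,x+Q_{\Delta^3},p)$. By Lemma 2.8(i), whp it equals $\deg(f,p+Q_{\Delta^2},p)$. Since $u$ is random, the conditional law of $p$ given $w$ differs negligibly from that of the point $p$ in Proposition 3.2. So this degree is $1$ whp, and $F'$ is regular by Lemma 2.8(i).

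By Theorem 5.3, some $F'_v$ is regular and $M^{1.35}$-stationary. Apply Proposition 3.3(i) to it with $g=1$. For some realization of $F'_v$, at least half of $Q_{R_1}$ is anchored, where $R_1>M^{1.3}$. Thus $F$ attains a number greater than $2M$, a contradiction. ∎

**Theorem 6.2.** *For $n\ge4$, the group $\mathrm{SL}_n(\mathbb Z)$ has no combing.*

**Proof.** Let $(F_t)$ be a combing with constant $K$, and let $R_0$ be given by Theorem 6.1. For large $t$, the map $F_t$ fixes the finitely many matrices $T(u)$ with $|u|\le R_0$. But the image of $F_t$ lies in the ball of radius $t$, which is finite. This contradicts Theorem 6.1. ∎

**Corollary 6.3.** *Let $n\ge4$. A finitely generated group that is quasi-isometric to $\mathrm{SL}_n(\mathbb Z)$, or that has $\mathrm{SL}_n(\mathbb Z)$ as a retract, has no combing.*

**Proof.** Combability is invariant under quasi-isometry (see [3, Section 2.1]). A combing composed with a retraction gives a combing of the retract, after a uniform subdivision of time. ∎

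**Example 6.4.** The groups $\mathrm{GL}_n(\mathbb Z)$ and $\mathbb Z^n\rtimes\mathrm{SL}_n(\mathbb Z)$, $n\geq4$, are not combable. Neither is a torsion-free subgroup of finite index in $\mathrm{SL}_n(\mathbb Z)$, although it has a finite classifying space [1] and a quadratic Dehn function ([13] for $n\ge5$, [7] for $n\geq4$).

**Remark 6.5.** The group $\mathrm{SL}_2(\mathbb Z)$ is virtually free and hence combable. The case $n=3$ is not settled here. We used $n\ge4$ for the short paths in $\mathrm{SL}_{n-1}(\mathbb Z)$ in Proposition 3.3, and for the hyperbolic elements and changes of basis in $\mathrm{SL}_{n-2}(\mathbb Z)$ in Sections 4 and 5.
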